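# Convergence of the harmonic explorer to SLE₄ in the natural parameterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the harmonic explorer on a lattice of mesh $\delta$, run at a constant multiple of $\delta^{-3/2}$ steps per unit time, converges to $\mathrm{SLE}_4$ parameterized by its $3/2$-dimensional Minkowski content. The main ingredient is a sharp estimate, uniform over all simply connected lattice domains, for the probability that the explorer visits a given point.

## 1 Introduction

The classical convergence theorems for the Schramm–Loewner evolution describe the shape of a lattice curve, but not the number of steps it takes. Lawler and Sheffield [LS] introduced a natural parameterization of $\mathrm{SLE}_\kappa$ as the candidate limit of this number. Lawler and Rezaei [LR] proved that the Minkowski content of the curve exists and gives this parameterization. The question behind both papers is whether lattice curves converge when time is measured by counting steps.

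For loop-erased random walk this was proved by Lawler and Viklund [LV], using a one-point estimate that Beneš, Lawler and Viklund [BLV] derived from a determinantal identity. For percolation it is due to Garban, Pete and Schramm [GPS] and Holden, Li and Sun [HLS], with the exact normalization given in [DGLZ]. For the uniform spanning tree, where the content is area, see [HS]. A recent preprint [O] treats random-cluster interfaces with $1\le q<4$, that is, $4<\kappa\le 6$. In each case the curve comes from an underlying configuration that can be resampled in part of the domain.

We answer the question for the harmonic explorer of Schramm and Sheffield [SS], which is the example given in [LR] for $\kappa=4$. This curve is specified only by its forward transition probabilities, and these depend on the whole past. Its convergence up to reparameterization is proved in [SS], and a rate is given in [LMZ]. To our knowledge, even the growth exponent of its length had not been established, and no lattice curve was known to converge to $\mathrm{SLE}_4$ in the natural parameterization.

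Let $\mathbb T$ be the triangular lattice with unit edges. A *lattice domain* $(D,a,b)$ is a Jordan domain bounded by edges of $\mathbb T$, together with the midpoints $a\ne b$ of two boundary edges. The vertices on the counterclockwise arc from $a$ to $b$ get color 1, and the other boundary vertices get color 0.

The explorer $\gamma$ starts at $a$. Before each step it is at the midpoint of an edge whose ends have different colors. Let $v$ be the third vertex of the triangle ahead. If $v$ has no color, it gets color 1 with probability $h(v)$ and color 0 otherwise, where $h$ is the discrete harmonic extension of the colors assigned so far. The explorer then moves through the center of the triangle to the midpoint of its other two-colored edge. It reaches $b$ after a finite number $N$ of steps.

For a simply connected domain $D$ with marked boundary points $a,b$, let $\phi:D\to\mathbb H$ be conformal with $\phi(a)=0$ and $\phi(b)=\infty$. Let $\theta_D=\arg\phi$, let $\rho_D(z)$ be the conformal radius, and put
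$$G_D(z)=\rho_D(z)^{-1/2}\sin\theta_D(z).$$
If $\eta$ is $\mathrm{SLE}_4$ in $D$, then $\mathbb P\{\operatorname{dist}(z,\eta)\le t\}\sim\hat c\,t^{1/2}G_D(z)$ for a constant $\hat c$ [LR]. In the *natural parameterization*, the time needed to traverse an interior subarc $V$ of $\eta$ is
$$\operatorname{Cont}(V)=\lim_{t\downarrow0}t^{-1/2}\operatorname{Area}\{z:\operatorname{dist}(z,V)\le t\}.$$

**Theorem 1.1.** *There exists $c_0\in(0,\infty)$ such that the following holds. Let $D$ be a Jordan domain with distinct boundary points $a,b$. Let $(D_\delta,a_\delta,b_\delta)$ be lattice domains for $\delta\mathbb T$ whose boundaries have bounded length and converge uniformly, as curves, to $\partial D$, with $a_\delta\to a$ and $b_\delta\to b$.*

*Let $\gamma_\delta$ be the harmonic explorer in $D_\delta$, with each of its $N_\delta$ steps taking time $c_0\delta^{3/2}$. Let $\eta:[0,T]\to\overline D$ be $\mathrm{SLE}_4$ from $a$ to $b$ in the natural parameterization. Extend both curves to be constant after their lifetimes. Then they can be coupled so that, as $\delta\to0$,*
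$$\sup_{t\ge0}|\gamma_\delta(t)-\eta(t)|\to0\ \text{ in probability},\qquad c_0\delta^{3/2}N_\delta\to T\ \text{ in }L^1 .$$
*In particular, $c_0\delta^{3/2}\,\mathbb E[N_\delta]\to\hat c\int_DG_D\,dA$.*

Most of the work goes into the following analogue of the theorem of [BLV].

**Theorem 1.2.** *There exist $c_*\in(0,\infty)$ and $v>0$ such that, for every lattice domain $(D,a,b)$ and every center $z$ of a triangle in $D$,*
$$\mathbb P\{z\in\gamma\}=c_*\,\rho_D(z)^{-1/2}\big[\sin\theta_D(z)+O(\rho_D(z)^{-v})\big],$$
*with an absolute implied constant.*

The constants are related by $c_0=\sqrt3\,\hat c/(4c_*)$. We do not compute $c_*$.

### 1.1 Outline of the paper

Section 2 shows that $G$ is almost a martingale for the explorer, with errors that are summable over scales. This gives the one-point upper bound. It also shows that the explorer is unlikely to return to a point that it has approached and left.

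Section 3 deduces Theorem 1.1 from Theorem 1.2. As in [LR], we compare two normalized hitting indicators in $L^2$. After a truncation, the contributions of distant points are orthogonal martingale increments, so no two-point asymptotics are needed.

Section 4 proves Theorem 1.2. The scaling limit controls the probability of getting close to $z$. The difficulty is to show that the last microscopic factor does not remember the domain. We prove that two explorers with different pasts can be made to follow exactly the same lattice path over a macroscopic distance, with probability bounded below.

Let $p$ be the worst such probability at scales up to $R$, and suppose it is small. The two limiting SLE curves share an arc with positive probability. Along this arc the explorers are close, so they can try to merge at $m$ different places on smaller scales. After a success they stay together with a probability that does not depend on $m$. This gives $2p\ge cmp-m^2p^2$, which is impossible for large $m$ and small $p$.

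## 2 Preliminaries

### 2.1 Notation and random walk estimates

The mesh is 1 except in Section 3. The constants $c,C$ and the small exponent $\beta>0$ are absolute and may change from line to line.

A *state* $X$ is a lattice domain $(D,a,b)$ together with a possible initial path $\gamma[0,n]$. Its *tip* is $\gamma(n)$. We use the following notation.

- $V_X$ is the set of colored vertices. It is connected.
- $h_X$ is the harmonic extension of the colors, made affine on each triangle.
- $g_X$ is the Green's function of simple random walk killed on $V_X$.
- $\Omega_X=D\setminus\gamma[0,n]$.
- $D_X$ is the component adjacent to $b$ of $D$ minus the closed traversed triangles. The other components are *cut off*, and $h_X$ is 0 or 1 on each of them.

The continuation from $X$ is the explorer in the lattice domain $D_X$. We denote its law by $\mathbb P_X$, the state after $k$ more steps by $X_k$, and the final state by $X_\infty$. The process $h_{X_k}(w)$ is a martingale [SS, Lemma 3.1 and Remark 3.2].

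The two arcs of $\partial\Omega_X$, or of $\partial D_X$, between the tip and $b$ carry the colors 0 and 1. A colored vertex, or a point of $\partial D_X$, is joined to the arc of $\partial\Omega_X$ of its own color by a segment of length at most 1. A vertex $v$ that is about to be colored has neighbors of both colors, so
$$1/6\le h_X(v)\le5/6,\qquad g_X(v,v)\le3.\tag{2.1}$$

A lattice path with $n$ edges has weight $6^{-n}$. We use the Beurling estimates for Brownian motion and random walk freely [La, LL]. For disjoint vertex sets, let
$$\mathcal C(K,K')=\sum_{x\in K}P^x\{\text{the walk hits }K'\text{ before returning to }K\}.$$
This effective conductance is symmetric, and is increasing and subadditive in each argument. It is at most $C(M)$ if $\operatorname{diam}K\le M\operatorname{dist}(K,K')$. It is at least $c$ if $K$ and $K'$ are connected and both cross an annulus whose radii have ratio 2.

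**Lemma 2.1.** *Let $\omega_X(w)$ be the harmonic measure from $w$ of the arc of color 1 in $\Omega_X$. There is $\alpha\in(0,1/2)$ such that $|h_X(w)-\omega_X(w)|\le C\operatorname{dist}(w,\partial\Omega_X)^{-\alpha}$.*

*Proof.* Let $d$ be this distance. We may assume that $d$ is large and that $w$ is a vertex. Couple a walk and a Brownian motion from $w$ so that they stay within $d^{2/3}$ for $d^{2.2}$ steps, except with probability $O(d^{-1})$ [LL, Chapter 7]. By the Beurling estimate, applied to each process separately, the following hold except with probability $O(d^{-\beta})$.

- During this period the Brownian motion comes within $3d^{2/3}$ of $\partial\Omega_X$, first at time $T$. It then moves at most $d^{5/6}$ before exiting.
- After the walk first comes within $5d^{2/3}$ of $\partial\Omega_X$, it moves at most $d^{5/6}$ before hitting $V_X$.

At time $T$ the walk has come that close but has not been stopped, and the segment between the two processes lies in $\Omega_X$. So a path in $\Omega_X$ of diameter $O(d^{5/6})$ joins the Brownian exit point to the arc whose color the walk finds.

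Map $\Omega_X$ to the disk with $w\mapsto0$. By the Beurling estimate, the image of this path has diameter $O(d^{-1/12})$. The two processes therefore find different colors only if the image of the exit point is that close to the image of the tip or of $b$. This has probability $O(d^{-1/12})$. ∎

For a measure $\nu$ on vertices, write $g_X(\nu,\nu)=\sum_{x,y}\nu(x)\nu(y)g_X(x,y)$.

**Lemma 2.2.** *For $\lambda>0$,*
$$\mathbb P_X\{g_X(\nu,\nu)-g_{X_\infty}(\nu,\nu)\ge\lambda^2\}\le C\lambda^{-1}\min\{\nu(h_X),\nu(1-h_X)\}.$$

*Proof.* Suppose that the step from a state $Y$ gives a new vertex $v$ the color $\xi$. Let $H=\sum_x\nu(x)P^x\{\text{hit }v\text{ before }V_Y\}$. Then $\nu(h)$ changes by $H(\xi-h_Y(v))$, and $g(\nu,\nu)$ decreases by $H^2g_Y(v,v)$.

By (2.1), the quadratic variation of $\nu(h)$ is at least $1/108$ times the total decrease of $g(\nu,\nu)$. Now apply the weak $L^1$ inequality for the square function [Bu] to the nonnegative martingales $\nu(h)$ and $\nu(1-h)$. ∎

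### 2.2 SLE₄

$\mathrm{SLE}_4$ in $\mathbb H$ is a simple curve that stays in $\mathbb H$ after time 0 and tends to infinity. We use the following results.

**(S1) Convergence** [SS, Theorem 3.3]. As $\operatorname{dist}(\phi^{-1}(i),\partial D)\to\infty$, the curve $\phi\circ\gamma$, parameterized by capacity, converges in law to $\mathrm{SLE}_4$, uniformly on $[0,\infty]$ in the spherical metric.

**(S2) Support** [TY]. Given a compact simple arc from 0 into $\mathbb H$, an initial segment of $\mathrm{SLE}_4$ is uniformly as close to it as we wish with positive probability.

Consequently, if a compact $K\subset\overline{\mathbb H}$ misses some simple path from 0 to $\infty$ in $\mathbb H$, then $\mathrm{SLE}_4$ avoids $K$ with positive probability. To see this, follow the path to a great height and apply the boundary estimate of [AK].

**(S3) Local absolute continuity** [LSW1, Section 5; SW]. Let $\Omega'\subset\Omega$ be simply connected domains that agree near a prime end $a$. Run $\mathrm{SLE}_4$ from $a$ in each, with arbitrary targets, until it hits a given closed set. On stopped paths that lie in $\Omega'$ apart from their starting point, the two laws are mutually absolutely continuous.

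**(S4) Reversibility** [Z]. The reversal of $\mathrm{SLE}_4$ from $a$ to $b$ is $\mathrm{SLE}_4$ from $b$ to $a$.

**(S5) Minkowski content** [LR, Theorems 1.1 and 3.1, Proposition 4.3, and conformal covariance]. For $t\le\operatorname{dist}(z,\partial D)/2$,
$$\mathbb P\{\operatorname{dist}(z,\eta)\le t\}=\hat c\,t^{1/2}G_D(z)\big[1+O((t/\rho_D(z))^\beta)\big].$$
Almost surely, the measures $t^{-1/2}1\{\operatorname{dist}(z,\eta)\le t\}\,dA(z)$ converge vaguely in $D$ to a measure $\mu$ with mean $\hat c\,G_D\,dA$. When $\int_DG_D\,dA<\infty$, the function $t\mapsto\mu(\eta[0,t])$ is continuous and strictly increasing, and it defines the natural parameterization.

We will use (S1) as follows. Rescale lattice domains $D_j$ so that the mesh tends to zero. Suppose that a fixed point $z$ satisfies $\operatorname{dist}(z,\partial D_j)\asymp1$ and $\sin\theta_{D_j}(z)\ge c$, and normalize $|\phi_j(z)|=1$. Along a subsequence, $\phi_j^{-1}$ converges locally uniformly to a conformal map $\phi^{-1}$ onto the Carathéodory kernel $\Omega$.

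Along a further subsequence we can couple the explorers with an $\mathrm{SLE}_4$ curve $\eta$ in $\Omega$ so that $\phi_j\circ\gamma_j\to\phi\circ\eta$ almost surely. Then $\gamma_j\to\eta$ uniformly on compact intervals of capacity time in $(0,\infty)$. The pieces outside a sufficiently large such interval eventually avoid any given compact subset of $\Omega$. We call this *passing to a limit*.

### 2.3 Green's function

Fix the center $z$ of a triangle. Let $d(X)$ be the distance from $z$ to the union of $\partial D$ and the traversed triangles, and let
$$\tau_s=\min\{k:d(X_k)\le s\}.$$
Thus $\{\tau_0<\infty\}=\{z\in\gamma\}$, and $d$ decreases by at most 1 in a step. If $d(X)>0$, let $\rho(X)\asymp d(X)$ be the conformal radius at $z$ of the untraversed component containing $z$. Put
$$S(X)=\sin(\pi h_X(z)),\qquad G(X)=\rho(X)^{-1/2}S(X),\qquad F(X)=\mathbb P_X\{\tau_0<\infty\}.$$
All three vanish when $z$ is cut off.

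Let $\nu$ be uniform on the three vertices nearest to $z$. Then $g_X(\nu,\nu)=c\log(d(X)+1)+O(1)$. By Lemma 2.2, we can fix an absolute constant $q\ge10$ such that
$$\mathbb P_X\{\tau_s<\infty\}\le CS(X),\qquad 2\le s\le2d(X)/q.\tag{2.2}$$

The next proof is a quantitative form of the Loewner expansion used in [LSW2] and [SS, Proposition 4.1].

**Lemma 2.3.** *There is $u>0$ such that, if $d=d(X)$, $\max\{2,d/q\}\le s\le d$, and $\sigma\le\tau_s$ is a stopping time, then*
$$|\mathbb E_X[G(X_\sigma)]-G(X)|\le Cd^{-1/2-u}.$$

*Proof.* We may assume that $d$ is large and take $D_X$ as the initial domain. Let $\hat\rho_n,\theta_n,\hat G_n$ be the conformal radius, angle and function $G$ at $z$ in the slit domain $\Omega_{X_n}$. By Lemma 2.1 and the Beurling estimate, $\hat G_n=G(X_n)+O(d^{-1/2-\alpha})$ for $n\le\sigma$, before the last step.

Put $\epsilon=d^{-\alpha/3}$ and $\chi=\epsilon^{1/5}$. We divide time into blocks, starting a new block at time $m$ only if $m<\sigma$ and $\sin\theta_m\ge\chi$.

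For such a block, let $\phi$ uniformize $\Omega_{X_m}$ with $\phi(z)=e^{i\theta}$, where $\theta=\theta_m$. Let $f_n(\zeta)=\zeta+t_n/\zeta+\cdots$ map $\mathbb H\setminus\phi(\gamma[m,n])$ onto $\mathbb H$, and let $W_n$ be the image of the tip. The block ends when $t_n+W_n^2\ge\epsilon^2$, in which case it is *complete*, or when $n=\sigma$.

A single step has harmonic measure $O(d^{-1/2})$ from $z$. Its image under $f_n\circ\phi$ thus has diameter $O(d^{-1/2}/\chi)=o(\epsilon)$. By [LSW2, Lemma 2.1], the hull of the whole block has radius $O(\epsilon)$, and the final values satisfy $W=O(\epsilon)$ and $t=O(\epsilon^2)$. For $|\zeta|\asymp1$,
$$f(\zeta)=\zeta+t/\zeta+O(\epsilon^3),\qquad f'(\zeta)=1-t/\zeta^2+O(\epsilon^3).$$
With $Y=t-W^2/2$, these give
$$\arg(f(\zeta)-W)-\arg\zeta=\operatorname{Im}(1/\zeta)\,[-W+2Y\operatorname{Re}(1/\zeta)]+O(\epsilon^3),\tag{2.3}$$
$$\hat G_n/\hat G_m=1+W\cos\theta-Y(\cos^2\theta+\cos2\theta)+O(\epsilon^3/\chi),\tag{2.4}$$
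$$\log(\hat\rho_m/\hat\rho_n)=2t\sin^2\theta+O(\epsilon^3/\chi).\tag{2.5}$$

Use (2.3) with $1/\zeta=e^{-i\theta}$ and with $1/\zeta=e^{-i\theta}+\chi/100$. The corresponding points remain at distance comparable to $d$ from the boundary during the block. Since $h$ is a martingale, Lemma 2.1 shows that the left side of (2.3) has conditional mean $O(\epsilon^3)$. Solving the two equations, we find that $W$ and $Y$ have conditional means $O(\epsilon^3/\chi^2)$.

By (2.4), the conditional mean change of $\hat G$ in a block is $O(d^{-1/2}\epsilon^3/\chi^2)$. Since $3t=t+W^2+2Y$, the conditional mean of (2.5) is at least
$$\tfrac23\chi^2\epsilon^2\,\mathbb P\{\text{complete}\}-C\epsilon^3/\chi.$$
The total decrease of $\log\hat\rho$ is $O(1)$, and at most one block is incomplete. Hence the expected number of blocks is $O(\chi^{-2}\epsilon^{-2})$. Their total error is $O(d^{-1/2}\epsilon/\chi^4)=O(d^{-1/2}\chi)$.

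If the blocks stop before $\sigma$, then $S=O(\chi)$ at that time. Since $S$ is a supermartingale, the remaining contribution is also $O(d^{-1/2}\chi)$. Take $u=\alpha/15$. ∎

**Proposition 2.4.** *Let $d=d(X)$. Then*
$$\mathbb P_X\{\tau_s<\infty\}\le C(s+1)^{1/2}G(X)\qquad\text{if }d\ge2q,\ 0\le s\le d/q.\tag{2.6}$$
*In particular, $\mathbb P_X\{\tau_s<\infty\}\le C((s+1)/d)^{1/2}$ for all $s\ge0$. If $2\le s\le d$ and $\sigma\le\tau_s$ is a stopping time, then*
$$|\mathbb E_X[G(X_\sigma)]-G(X)|\le Cd^{-1/2-u}+Cs^{-u}G(X).\tag{2.7}$$

*Proof.* For $s_k=dq^{-k}\ge2$, let $P_k=\mathbb P_X\{\tau_{s_k}<\infty\}$ and $M_k=\mathbb E_X[G(X_{\tau_{s_k}})]$. By (2.2), $P_{k+1}\le Cs_k^{1/2}M_k$. In particular $M_1\le CM_0$. For $k\ge1$, Lemma 2.3 gives
$$M_{k+1}\le M_k+Cs_k^{-1/2-u}P_k\le M_k+Cs_k^{-u}M_{k-1}.$$
Since $\sum s_k^{-u}\le C$, we get $M_k\le CM_0$ for all $k$, and (2.6) follows. Summing the errors of Lemma 2.3 over the scales visited before $\sigma$ gives (2.7). ∎

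### 2.4 Return estimates

The first lemma is a version of the crossing estimates in [SS, Section 6] and [KS, Section 4.4]. We prove the form that we need.

**Lemma 2.5.** *Let $(D,a,b)$ be a lattice domain and let $\mathbb A=\{r<|w-z|<R\}$, where $r\ge1$ and $\operatorname{dist}(z,\partial D)\le r$. Call a component of $D\cap\mathbb A$ monochromatic if its boundary in $\mathbb A$ meets at most one of the two arcs. The probability that $\gamma$ crosses $\mathbb A$ inside some monochromatic component is at most $C(r/R)^\beta$.*

*Proof.* We may assume that $R/r$ is large and that $\partial D$ crosses $\mathbb A$. By symmetry, it suffices to treat the union $\mathcal U$ of the components that do not meet color 1. Let $t=\sqrt{rR}$, and let $\Sigma$ be the set of vertices of $\mathcal U$ with $t\le|x-z|\le3t$. For $x\in\Sigma$, let $\nu(x)$ be the probability of hitting $\partial D$ before returning to $\Sigma$.

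Decomposing at the first visit to $\Sigma$ shows that $\nu(h)$ is the weight of the paths through $D$ that go from $\partial D$ to color 1 and visit $\Sigma$. Decomposing at the last visit gives
$$\nu(h)=\sum_{x\in\Sigma}P^x\{\text{exit $D$ at color 1 before returning to }\Sigma\}.$$
Such a walk must reach radius $t/2$ or $6t$ without returning to $\{t\le|x-z|\le3t\}$. It must then reach the edge of $\mathbb A$ without hitting $\partial D$. The conductance bound and the Beurling estimate give $\nu(h)\le C(r/R)^\beta$.

If $\gamma$ crosses $\mathbb A$ in $\mathcal U$, the vertices of color 1 along it contain a connected set $K\subset\Sigma$ that crosses the middle annulus. The decrease of $g(\nu,\nu)$ is then at least the weight of the paths from $\partial D$ to $\partial D$ that visit $K$. This weight is $\mathcal C(K,\partial D)\ge c$. Apply Lemma 2.2. ∎

**Lemma 2.6.** *Let $U_s$ be the component of $D_X\cap B(z,s)$ containing $z$, where $s\ge1$. Suppose that the tip lies in $B(z,s)\cap\partial U_s$. Then the probability that the explorer leaves $B(z,R)$ and later visits $U_s$ is at most $C(s/R)^\beta$.*

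*Proof.* Take $D=D_X$, assume that $R/s$ is large, and choose a generic radius $t\asymp\sqrt{sR}$. Each component of $D\setminus\overline{U_t}$ is cut off by a single arc of the circle. Let $D^b$ be the component adjacent to $b$, if there is one, and let $l$ be its arc. The other components meet only one color. By Lemma 2.5, except with probability $C(s/R)^\beta$, a first exit from $B(z,R)$ can occur only in $D^b$.

Suppose that it occurs there, and let $Y$ be the state at the end of that step. Each earlier excursion into $D^b$ has both ends on $l$ and lies in $B(z,R)$. The region that it encloses with $l$ also lies in $B(z,R)$, so the current excursion is outside all these regions. Therefore the tip can be joined to $b$ in $\Omega_Y\cap D^b$.

It follows that no path in $\Omega_Y\cap U_t$ joins the two colors. A later visit to $U_s$ thus requires a crossing of $\{s<|w-z|<t-2\}$ in a monochromatic component for $D_Y$. Apply Lemma 2.5 again. ∎

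If $0<\tau_s<\infty$ and $s\ge2$, then at time $\tau_s$ either $z$ is cut off or the hypothesis of Lemma 2.6 holds with $s+2$. Indeed, the last triangle is visible from $z$ along a segment.

Apply this at the times $\tau_{2^{-j}s}$, and use Proposition 2.4 before and after the stage in which the path leaves $B(z,R)$. Summing over $j$ gives, for $0\le t\le s\le d(X)$ and $s\ge2$,
$$\mathbb P_X\{\tau_t<\infty,\ \gamma[\tau_s,\tau_t]\not\subset B(z,R)\}\le C\Big(\frac{t+1}{d(X)}\Big)^{1/2}\Big(\frac sR\Big)^\beta.\tag{2.8}$$

## 3 Convergence in the natural parameterization

In this section we assume Theorem 1.2 and work in the setting of Theorem 1.1. The mesh is $\delta$, and $\tau_s(z)$ and $G$ are defined using Euclidean distances after scaling.

### 3.1 Main estimate

For a center $z$ and $t\ge\delta$, let
$$J_0(z)=\frac{1\{\tau_0(z)<\infty\}}{c_*\delta^{1/2}},\qquad J_t(z)=\frac{1\{\tau_t(z)<\infty\}}{\hat c\,t^{1/2}}.$$
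Fix a continuous function $f$ with compact support in $D$. Constants may now depend on $f$ and $D$. For a function $J$ on centers, write $\langle J\rangle=\frac{\sqrt3}4\delta^2\sum_zf(z)J(z)$.

**Proposition 3.1.** $\displaystyle\lim_{t\downarrow0}\limsup_{\delta\downarrow0}\mathbb E|\langle J_0\rangle-\langle J_t\rangle|=0.$

*Proof.* Fix a small $\epsilon$, and let $t=0$ or $t\ge\delta$, with $t+\delta\ll\epsilon$. Let $\tilde J_t(z)$ be $J_t(z)$ times the indicator of the event that
$$\gamma[\tau_s(z),\tau_t(z)]\subset B(z,\sqrt s)\quad\text{for every }s=2^{-k}\epsilon\ge2(t+\delta),\ k\ge0.$$
By (2.8), $\mathbb E[J_t(z)-\tilde J_t(z)]\le C\epsilon^\beta$. Put
$$m(z)=\mathbb E[\tilde J_t(z)\mid\gamma[0,\tau_\epsilon(z)]],\qquad\Delta(z)=\tilde J_t(z)-m(z).$$

The variable $\Delta(z)$ vanishes if $\tau_\epsilon(z)=\infty$. Otherwise it is determined by the time the path next leaves $B(z,\sqrt\epsilon)$. If $|z-w|>3\sqrt\epsilon$ and $\tau_\epsilon(z)<\tau_\epsilon(w)$, this happens before $\tau_\epsilon(w)$. Conditioning at the later of the two times gives $\mathbb E[\Delta(z)\Delta(w)]=0$.

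Now let $r=|z-w|\le3\sqrt\epsilon$. We claim that
$$\mathbb E[\tilde J_t(z)\tilde J_t(w)]\le C/(r+\delta).$$
By Proposition 2.4, $\mathbb E[J_t(z)]\le C$. If $r^2\le40(t+\delta)$, the claim follows from $J_t(w)\le C(t+\delta)^{-1/2}$.

Otherwise, let $s$ be the largest number $2^{-k}\epsilon$ with $\sqrt s\le r/3$. Suppose by symmetry that $\tau_t(z)\le\tau_t(w)$. At time $\tau_t(z)$ the tip is outside $B(w,\sqrt s)$. So $\tilde J_t(w)\ne0$ forces $\tau_t(z)<\tau_s(w)$. On this event the conditional mean of $J_t(w)$ at time $\tau_t(z)$ is at most $Cs^{-1/2}\le C/r$. This proves the claim.

We also have $\mathbb E[m(z)m(w)]\le C\epsilon^{-1/2}$. Summing over the close pairs gives $\mathbb E[\langle\Delta\rangle^2]\le C\sqrt\epsilon$. Therefore
$$\mathbb E|\langle J_t\rangle-\langle M_t\rangle|\le C\epsilon^\beta,\qquad M_t(z):=\mathbb E[J_t(z)\mid\gamma[0,\tau_\epsilon(z)]].\tag{3.1}$$

Let $X$ be the state at time $\tau_\epsilon(z)$. By Theorem 1.2, $M_0(z)-G(X)\to0$ uniformly in $X$ and $z$ as $\delta\to0$. The same holds for $M_t(z)-G(X)$ when $\delta\to0$ and then $t\to0$. For states with $S(X)$ bounded below, this follows by passing to a limit and using (S5). For the remaining states, both terms are $O(\epsilon^{-1/2}S(X))$ by (2.6).

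Thus the limit in the proposition is at most $C\epsilon^\beta$, by (3.1). Let $\epsilon\to0$. ∎

### 3.2 Natural length

*Proof of Theorem 1.1.* By Radó's theorem [P, Theorem 2.11], the conformal maps onto $D_\delta$ converge uniformly. Parameterize the curves by capacity, compactified to $[0,1]$. By (S1), we can couple them so that $\gamma_\delta\to\eta$ uniformly in probability. For fixed $t>0$,
$$\hat c\,\langle J_t\rangle\to t^{-1/2}\int f(z)\,1\{\operatorname{dist}(z,\eta)\le t\}\,dA(z).$$

Let $c_0=\sqrt3\,\hat c/(4c_*)$, and let $\mu_\delta$ give mass $c_0\delta^{3/2}$ to each visited center. Then $\mu_\delta(f)=\hat c\langle J_0\rangle$. Proposition 3.1 and (S5) show that $\mu_\delta(f)\to\mu(f)$ in probability.

The $r$-neighborhood of $\partial D_\delta$ has area $O(r)$. By Proposition 2.4, its expected $\mu_\delta$-mass is $O(\sqrt r)$ for $r\ge\delta$. The same bound holds for $\mu$ near $\partial D$. Hence $\mu_\delta\to\mu$ weakly on $\mathbb C$, in probability. By Theorem 1.2 the expected total masses converge, so the total masses converge in $L^1$.

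Let $m_\delta$ be the measure on $[0,1]$ that spreads mass $c_0\delta^{3/2}$ over each step in proportion to arc length. Take any subsequence along which the convergences above are almost sure. Every weak limit $m$ of $m_\delta$ satisfies $\eta_*m=\mu$. Since $\eta$ is injective, $m[0,t]=\mu(\eta[0,t])$.

This function is continuous and strictly increasing. So the distribution functions of $m_\delta$ and their inverses converge uniformly. Composing the curves with the inverses proves the theorem. ∎

## 4 Proof of Theorem 1.2

### 4.1 Comparing two explorers

A measure on finite continuations from $X$ is *dominated* if completing each continuation by the explorer gives a measure at most $\mathbb P_X$. A *partial coupling* from $(X,Y)$ is a measure on pairs of continuations whose two marginals are dominated. By the Markov property, partial couplings can be concatenated.

Let $X,Y$ have the same tip. A *common continuation* is a finite path that is possible from both states and colors the same new vertices $v_1,\dots,v_n$ in both. Let $h_i,h_i'$ be the two harmonic functions just before $v_i$ is colored, and put
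$$K=\{v_1,\dots,v_n\},\qquad\mathcal H=\sum_i(h_i(v_i)-h_i'(v_i))^2 .$$

**Lemma 4.1.** (a) *Let $U\supset K$ be a finite set of vertices uncolored in both $X$ and $Y$, with outer boundary $\partial_0\cup\partial_1\cup\partial_2$. Suppose that $\partial_0$ is colored identically in $X$ and $Y$, and that $|h_i-h_i'|\le\epsilon$ on $\partial_1$ for all $i$. Then*
$$\mathcal H\le6\epsilon^2\,\mathcal C(K,\partial_1)+6\,\mathcal C(K,\partial_2)\max_{x\in K}P^x\{\text{exit $U$ at }\partial_2\}.$$

(b) *Let $\mathcal E$ be a set of common continuations, none a prefix of another, on which $\mathcal H\le\Lambda$. Then*
$$\sum_{\mathcal E}\min\{\mathbb P_X,\mathbb P_Y\}\ge\frac{\mathbb P_X(\mathcal E)^2}{1+e^{8\Lambda}},\qquad\sum_{\mathcal E}|\mathbb P_X-\mathbb P_Y|\le(e^{8\Lambda}-1)^{1/2}.$$

*Proof.* (a) Let $U_i=U\setminus\{v_1,\dots,v_{i-1}\}$, and let $H_{l,i}$ be the probability that the walk from $v_i$ exits $U_i$ at $\partial_l$. Then $|h_i(v_i)-h'_i(v_i)|\le\epsilon H_{1,i}+H_{2,i}$.

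Consider the paths from $\partial_l$ to $\partial_l$ through $U$ that visit $K$. Decomposing according to the least $i$ for which $v_i$ is visited, their weight is
$$\sum_iH_{l,i}^2/g_{U_i}(v_i,v_i)\ge\tfrac13\sum_iH_{l,i}^2,$$
where $g_{U_i}$ is the Green's function of $U_i$. Decomposing at the first visit to $K$, their weight is at most $\mathcal C(K,\partial_l)\max_{x\in K}P^x\{\text{exit $U$ at }\partial_l\}$.

(b) Stop when the path belongs to $\mathcal E$ or is no longer a prefix of a member of $\mathcal E$. Let $Z=d\mathbb P_X/d\mathbb P_Y$ for the stopped path. A step with probabilities $p,p'$ multiplies the conditional second moment by $1+(p-p')^2/(p'(1-p'))$. By (2.1), $\mathbb E_Y[Z^2]\le e^{8\Lambda}$.

The second bound follows from the Cauchy–Schwarz inequality. So does the first, in the form
$$\mathbb E_Y[Z;\mathcal E]^2\le\mathbb E_Y[Z\wedge1;\mathcal E]\;\mathbb E_Y[Z+Z^2].\qquad∎$$

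### 4.2 Straight states

A *frame* is a system of coordinates given by a similarity $w\mapsto y+\lambda w$. Its *center* is $y$ and its *scale* is $|\lambda|$. In frame coordinates, let $Q(L)=[-L,L]^2$. A path $\zeta$ is *straight with tolerance $W$* if
$$|\operatorname{Im}\zeta(t)|<W,\qquad\operatorname{Re}\zeta(t)>\operatorname{Re}\zeta(s)-W\qquad(s\le t).$$
Tolerances add under concatenation.

A state is *$L$-straight* for the frame if:

- $Q(L)$ lies in its initial domain and its tip lies in $Q(1)$;
- its path consists of a part that avoids $Q(L)$, followed by a part that starts in $\{\operatorname{Re}w<-L\}$ and is straight with tolerance 1.

**Lemma 4.2.** *There are constants $A\ge100$ and $c>0$ such that the following holds for every 10-straight state $X$ of sufficiently large scale. In frame coordinates, $4\in D_X$ and $c\le h_X(4)\le1-c$. The tip can be joined to $4$ in $D_X\cap Q(9)$.*

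*Let $\phi$ uniformize $D_X$ with $|\phi(4)|=1$, and let $\mathcal N=\mathbb H\cap B(0,2c)$. Then $\phi^{-1}$ maps $\mathcal N$, and the hyperbolic geodesic from $ic$ to $\phi(4)$, into $Q(A/10)$.*

*Proof.* Inside $Q(10)$ the path lies in $\{\operatorname{Re}w<2,\ |\operatorname{Im}w|<1\}$. Call a crosscut of $\Omega_X$ a *hoop* if it lies in $Q(8)\setminus Q(5)$ and, when closed by a segment, winds once around 0.

The subarc of $\gamma$ between the ends of a hoop lies in $\{-9<\operatorname{Re}w<-4\}$. Together with the hoop it forms a Jordan curve in $Q(9)$ that surrounds $Q(4)$. So a hoop separates the tip and the point 4 from $b$, and the part that it cuts off lies in $Q(9)$. In particular, its ends have different colors.

Start two independent Brownian motions at 6 and stop them on $\partial\Omega_X$. With probability at least $c$, they go around the square annulus in opposite directions until they hit $\gamma$, so that their traces contain a hoop. Hence $\omega_X(6)(1-\omega_X(6))\ge c$. Harnack's inequality and Lemma 2.1 give the bound on $h_X(4)$, which implies $4\in D_X$.

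For $x=6,7$, let $\Sigma_x$ be the component of $\partial Q(x)\cap D_X$ through $x$. Prolonged by segments of lattice size, these arcs are hoops. They are therefore nested crosscuts of $D_X$ that separate the tip and 4 from $b$. The extremal distance between them is bounded below.

Both images $\phi(\Sigma_x)$ contain points of modulus at least 1. If $\phi(\Sigma_7)$ met $B(0,\epsilon)$, then so would $\phi(\Sigma_6)$, and their extremal distance would be at most $\pi/\log(1/\epsilon)$. Hence, for small $c$, the set $\phi^{-1}(\mathcal N)$ lies in the part cut off by $\Sigma_7$.

This part is connected, contains 4, and lies in $Q(9)$. The bound on the geodesic follows from the Gehring–Hayman theorem [P, Theorem 4.20]: the diameter of a geodesic is at most a constant times that of any path with the same ends. ∎

Fix this $A$. The lemma lets us pass to a limit along any sequence of $L$-straight states whose scales tend to infinity. The kernel $\Omega$ contains the interior of $Q(L)$ minus $\{\operatorname{Re}w\le2,\ |\operatorname{Im}w|\le1\}$.

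By erasing loops, we obtain a simple *guiding path* in $\Omega$. It starts at the initial prime end through $\phi^{-1}(\mathcal N)$, stays in $Q(A/10)$ until it meets $[4,\infty)$, and then follows the real axis.

**Lemma 4.3.** *For $L\ge A$ there is $c(L)>0$ such that, from any $2L$-straight state of sufficiently large scale, with probability at least $c(L)$ the continuation reaches $\{\operatorname{Re}w=L\}$ and is straight with tolerance $A$ until then.*

*Proof.* Otherwise, pass to a limit along states for which the scale tends to infinity and the probability tends to zero. By (S2), with positive probability $\phi\circ\eta$ closely follows the image of the guiding path up to the point $L+1$.

On this event, for large $j$, the explorer starts with a piece in $\phi_j^{-1}(\mathcal N)\subset Q(A/10)$ and then stays uniformly close to the guiding path. Such a path has tolerance $A$, a contradiction. ∎

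### 4.3 Coalescence

Fix a frame. An *attempt* is a continuation stopped at the first step that reaches $\{\operatorname{Re}w=A^5\}$. It is *admissible* if it is straight with tolerance $A^3$. Its *tail* is the sequence of steps starting with the first one that reaches $\{\operatorname{Re}w=A^4\}$. For two $A^6$-straight states, let
$$p(X,Y)=\sum_\xi\min\big\{\mathbb P_X\{\text{admissible with tail }\xi\},\ \mathbb P_Y\{\text{admissible with tail }\xi\}\big\}.$$
This is the largest mass of a partial coupling of admissible attempts with equal tails. The parts of such attempts before the tail lie in $Q(2A^4)$.

**Theorem 4.4.** *There are $r_1<\infty$ and $p_*>0$ such that $p(X,Y)\ge p_*$ for every frame of scale at least $r_1$ and all $A^6$-straight states $X,Y$.*

We first prove the corresponding fact for the limit curves. Let $T_x$ denote the hitting time of $\{\operatorname{Re}w=x\}$.

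**Lemma 4.5.** *Let $\Omega,\Omega'$ be limits of $A^6$-straight states. The $\mathrm{SLE}_4$ curves $\eta,\eta'$ in these domains can be coupled so that the following event $E$ has positive probability. Both curves are straight with tolerance $A/2$ until $T_{A^3+1}$, and they coincide up to parameterization between $T_A$ and $T_{A^3+1}$.*

*Proof.* Let $\Pi=\{A/5<\operatorname{Re}w<A^3+2,\ |\operatorname{Im}w|<1\}$. Let $\Omega_1\subset\Omega$ be a simply connected domain made of $\Pi$, a neighborhood of the initial prime end, and a thin neighborhood of the guiding path between them. We can arrange that $\Omega_1\setminus\Pi\subset Q(A/5)$.

Consider $\mathrm{SLE}_4$ in $\Omega_1$ with target $A^3+2$. Let $\xi$ be its final segment after the last visit to $\{\operatorname{Re}w=A/5+1\}$. By (S4) and (S3), the law of $\xi$ is equivalent to the law of the corresponding segment for $\mathrm{SLE}_4$ in $\Pi$ from $A/5$ to $A^3+2$. Let $\nu$ be the latter law, restricted to paths of tolerance 1. By (S2), $\nu\ne0$.

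Given $\xi$, the earlier part is $\mathrm{SLE}_4$ in $\Omega_1\setminus\xi$. By (S2), it stays in $\{\operatorname{Re}w<A/5+2\}$ with positive probability. When it does and $\xi$ has tolerance 1, the whole curve has tolerance $A/2$, and its segment between $T_A$ and $T_{A^3+1}$ is a function of $\xi$. Let $\bar\nu$ be the image of $\nu$ under this function.

By (S3), $\bar\nu$ is absolutely continuous with respect to the law of $\eta[T_A,T_{A^3+1}]$, restricted to the event that $\eta[0,T_{A^3+1}]$ has tolerance $A/2$. The same holds for $\eta'$, with the same $\bar\nu$. So the two restricted laws are not mutually singular. ∎

*Proof of Theorem 4.4.* Take $r_1$ large. Let $p(R)$ be the infimum of $p(X,Y)$ over frames of scale in $[r_1,R]$.

**Step 1: $p(R)>0$.** By Lemma 4.3, each explorer has probability at least $c$ of moving with tolerance $A$ until the first time that the triangle ahead has its center in $\{\operatorname{Re}w>2A\}$. From there, prescribe a self-avoiding path of triangles in that half-plane. It follows the segment to $3A$ and then the real axis, and beyond $4A$ it is the same for both explorers.

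No prescribed step is forbidden. If one were, the step would be forced the other way and would cut off the region ahead. The resulting state would still be 10-straight for a frame $3A$ times larger, which contradicts Lemma 4.2. So each step has probability at least $1/6$, and the number of steps is bounded in terms of $R$.

Suppose now that $p(R)\to0$. Since $p$ is nonincreasing, we can choose scales $R_j\to\infty$ and pairs $X^j,Y^j$ at those scales with
$$p(X^j,Y^j)\le2p_j,\qquad p_j:=p(R_j)\to0.\tag{4.1}$$
We call their frame the *large frame*, and use its coordinates unless we say otherwise. Pass to a limit for both sequences, and couple $\eta,\eta'$ as in Lemma 4.5.

**Step 2: places to try.** Let $L\ge A^6$ be an absolute constant, chosen in Step 3. Fix an integer $m$, and put $x_i=A^3+i/m$ for $0\le i\le m$.

For $1\le i\le m$, consider frames $\mathcal F$ whose square $Q_{\mathcal F}(2L)$ lies in $\{x_{i-1}<\operatorname{Re}w<x_i,\ |\operatorname{Im}w|<A\}$. Say that $\mathcal F$ is *available* if $\eta$ hits $Q_{\mathcal F}(1/2)$ before $T_{x_i}$ and is $2L$-straight for $\mathcal F$ at that hitting time.

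Almost surely on $E$, some frame in a fixed countable dense family is available. To see this, stop $\eta$ on the midline of the strip and map the remaining domain to $\mathbb H$. Consider the event that the image curve follows the vertical segment up to height $2^{-k}$ with uniform error at most $\epsilon2^{-k}$. By (S2), scaling and Blumenthal's law, it occurs for infinitely many $k$.

Take $\epsilon\ll\epsilon'\ll L^{-2}$. By Koebe's distortion theorem, the inverse map differs from a similarity on $B(i2^{-k},10L\epsilon'2^{-k})$ by $O(L^2\epsilon')$, in units corresponding to $\epsilon'2^{-k}$. For large such $k$, this gives an open set of available frames.

Choose a finite subfamily, and let $\sigma_i$ be the first time at which one of its frames becomes available. Call that frame the *small frame*, breaking ties in a fixed order. We take the subfamily so large that $\mathbb P(E,\sigma_i<\infty)\ge\frac34\mathbb P(E)$. Apply the same rule to $\eta'$. On $E$, it selects the same frame and the same point of the common arc.

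A stopping time of a continuous process is a limit in probability of stopping times with finitely many values whose level sets are continuity sets. Apply such rules to the explorers, round up to the end of a step, and diagonalize. We obtain stopping times of the two explorers that converge, almost surely along a subsequence, to $\sigma_i$ and its analogue for $\eta'$.

Let $X^{ij},Y^{ij}$ be the states at these times. Almost surely on $E\cap\{\sigma_i<\infty\}$, the following hold for large $j$:

- both states are $2L$-straight for the small frame;
- neither continuation has reached $\{\operatorname{Re}w=x_i\}$;
- both continuations have tolerance $3A/4$ in the large frame.

**Step 3: staying together.** Fix a sample as above. Let $X',Y'$ be obtained from $X^{ij},Y^{ij}$ by any admissible attempts for the small frame $\mathcal F$ with equal tails.

*Claim.* There is an absolute constant $c_1>0$ such that, for all large $j$ and all such $X',Y'$, there is a partial coupling of identical continuations from $(X',Y')$, of mass at least $c_1$, that completes both attempts for the large frame admissibly.

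These completed attempts automatically have equal tails. To prove the claim, run the explorer from $X'$ and impose four conditions.

(a) *Leaving the small attempt.* In small coordinates, the straight part of $X'$ has tolerance $2A^3$. Let $\mathcal F'$ have center $A^5$ in these coordinates and $2A^3$ times the small scale. By Lemma 4.3 for $\mathcal F'$, with probability at least $c(L)$ the continuation has tolerance $2A^4$ in small coordinates until it reaches real part $L/2$. During this phase its real part exceeds $90A^4$.

(b) *Finishing the large attempt.* The resulting state is $2A^4$-straight for the frame with center $A^3$ and $A$ times the large scale. By Lemma 4.3, with probability at least an absolute constant $c_2$, the next phase has tolerance $A^2$ in large coordinates until it reaches
$$I=\{\operatorname{Re}w=A^5,\ |\operatorname{Im}w|\le A^2\}.$$

(c) *Not returning.* After (a), the straight part of the path has tolerance $3A^4$ in small coordinates. All its visits to $Q_{\mathcal F}(L/4+1)$ therefore belong to a single crosscut of $Q_{\mathcal F}(L/3)$. So no path in $Q_{\mathcal F}(L/4)$ joins the two colors in the current domain. By Lemma 2.5, the second phase visits $Q_{\mathcal F}(4A^4)$ with probability at most $C(A^4/L)^\beta$.

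Fix $L$ so that this is at most $c_2/2$. Then the event $H$ that (a) and (b) hold without such a visit has probability at least $2c_3$, where $c_3$ is absolute.

(d) *Avoiding the past.* Let $\Gamma=\eta[T_A,\sigma_i]$. There is $\epsilon_1>0$, depending on the sample, with the following property. For large $j$ and all $X'$, with probability at least $c_3$, the event $H$ occurs and the continuation stays at distance at least $\epsilon_1$ from $\Gamma$.

If not, pass to a limit along counterexamples with $\epsilon_1\to0$, normalizing at the point 4 of $\mathcal F'$. The kernel $\Omega^*$ is disjoint from $\Gamma$.

It also contains $I$. Indeed, as in Lemma 4.2, an arc of $\partial Q_{\mathcal F}(L)$ and a subarc of $\Gamma$ form a Jordan curve surrounding a rectangle that contains all admissible small attempts. Follow a path in $\Omega\setminus\eta[0,\sigma_i]$ from $I$ until it hits that arc. Then follow the arc and the real axis of $\mathcal F$ to the normalization point. A neighborhood of this path lies in $D_{X'}$ for large $j$.

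By (S1), the continuation up to its visit to $I$ consists of two pieces. The first lies in $\phi_j^{-1}(\mathcal N)\subset Q_{\mathcal F'}(A/10)$, away from $\Gamma$. With probability as close to one as we wish, the second lies in a fixed compact subset of $\Omega^*$. This is a contradiction.

We may take $\epsilon_1$ smaller than the scale of the small frame. Let $\mathcal E$ be the set of continuations satisfying (a)–(d). It remains to bound $\mathcal H$ on $\mathcal E$ by an absolute constant.

Let $\epsilon_2\ll\epsilon_1$ and $\mathcal R=\{2A<\operatorname{Re}w<2A^5,\ |\operatorname{Im}w|<A^4\}$. For large $j$, the colorings of $X'$ and $Y'$ agree at the vertices of $\mathcal R\setminus Q_{\mathcal F}(2A^4)$ that are farther than $\epsilon_2/2$ from $\Gamma$. This is because only the common tail is present there. In particular, the members of $\mathcal E$ are common continuations.

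Let $U$ be the set of uncolored vertices of $\mathcal R\setminus Q_{\mathcal F}(2A^4)$ farther than $\epsilon_2$ from $\Gamma$. Divide its outer boundary as follows.

- $\partial_2$ consists of the vertices in $Q_{\mathcal F}(3A^4)$ or outside $\mathcal R$.
- $\partial_0$ consists of the other colored vertices.
- $\partial_1$ consists of the rest. These are at distance $\epsilon_2+o(1)$ from $\Gamma$.

The set $K$ of new vertices avoids $Q_{\mathcal F}(4A^4)$, up to one lattice spacing, and stays well inside $\mathcal R$. Thus $\mathcal C(K,\partial_2)\le C$. By (d), $\mathcal C(K,\partial_1)\le C(\epsilon_1)$.

Let $x\in\partial_1$. All vertices colored after $X^{ij}$ or $Y^{ij}$ are at distance at least $\epsilon_1/2$ from $x$. By the Beurling estimate, they change each harmonic function at $x$ by at most $C(\epsilon_2/\epsilon_1)^\beta$.

By Lemma 2.1 and the convergence of the curves, $h_{X^{ij}}(x)$ and $h_{Y^{ij}}(x)$ are uniformly within $o(1)$ of the corresponding harmonic measures in the two limiting slit domains. These domains, and the colors of their boundaries, agree within distance $A$ of $x$. So the two harmonic measures differ by $O(\epsilon_2^{1/2})$.

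Lemma 4.1(a) now gives
$$\mathcal H\le C+C(\epsilon_1)\big[(\epsilon_2/\epsilon_1)^\beta+o(1)\big]^2 .$$
For $\epsilon_2$ small and $j$ large, this is at most $C+1$. Since $\mathbb P_{X'}(\mathcal E)\ge c_3$, Lemma 4.1(b) proves the claim.

**Step 4: adding up the tries.** For large $j$, define a partial coupling $\pi_i$ from $(X^j,Y^j)$ in three stages.

1. Use the joint law of $X^{ij}$, $Y^{ij}$ and the small frame, restricted to the event that the conclusions of Steps 2 and 3 hold. Its mass is at least $\mathbb P(E)/2$.
2. Use a partial coupling of admissible small attempts with equal tails, scaled to have mass exactly $p_j$. It exists because the small scale, in lattice units, lies in $[r_1,R_j]$.
3. Use the claim.

Thus $\pi_i$ has mass at least $c_1p_j\mathbb P(E)/2$.

Let $Z_i\in[0,1]$ be the density of its first marginal with respect to $\mathbb P_{X^j}$. Let $\bar Z_i\ge Z_i$ be the density obtained from the first two stages alone. Then $\bar Z_i$ is determined by the path up to $T_{x_i}$, and its conditional mean given the path up to $T_{x_{i-1}}$ is at most $p_j$. Hence $\mathbb E[Z_iZ_k]\le p_j^2$ for $i\ne k$, and
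$$\mathbb E\Big[\Big(\sum_iZ_i-1\Big)^+\Big]\le\sum_{i<k}\mathbb E[Z_iZ_k]\le m^2p_j^2/2.$$
The same holds for the second marginal. Removing these two excess masses from $\sum_i\pi_i$ gives
$$p(X^j,Y^j)\ge mc_1p_j\mathbb P(E)/2-m^2p_j^2 .$$
Neither $c_1$ nor $\mathbb P(E)$ depends on $m$. Choose $m>6/(c_1\mathbb P(E))$ and let $j\to\infty$. This contradicts (4.1). ∎

### 4.4 One-point estimate

We return to a fixed center $z$. Deriving a ratio limit from a coupling is a familiar idea in percolation; see [GPS]. Here we must also control the influence of the distant past after the coupling has succeeded.

Two states *agree in a ball* if the ball lies in both initial domains, the traversed triangles that meet it and their colors are the same, and the tips coincide and lie in the ball. Fix a small absolute constant $\epsilon_0$, chosen below, and let
$$\mathcal S_r=\{X:\ r/2\le d(X)\le r,\ S(X)\ge\epsilon_0\}.$$

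**Corollary 4.6.** *For every $L\ge1$ there are $M_L<\infty$ and $c_L>0$ such that the following holds for large $s$ and $r=M_Ls$. From any $X,Y\in\mathcal S_r$ there is a partial coupling of mass $c_L$, with each path stopped at a stopping time, that leads to states $X',Y'$ such that:*

- *they agree in $B(z,Ls)$;*
- *they are 10-straight for a frame of scale $s$ in which $z$ has coordinate 4.*

*Proof.* Let $\ell=A^6L$. Take a frame of scale $s/(3A^4)$ in which $z$ has coordinate $\ell+12A^4$. Choose $M_L$ so that $Q(3\ell)\subset B(z,r/4)$.

By passing to a limit and using (S2), each explorer has probability bounded below of being $3\ell$-straight when it first hits $Q(1/2)$. Next apply Theorem 4.4. Finally, as in Step 3(a), continue with tolerance $2A^4$ until real part $\ell$.

For this last phase, apply Lemma 4.1(a) with $U$ the set of uncolored vertices in $Q(2\ell)\cap\{\operatorname{Re}w>2A^4\}$ and with $\partial_1$ empty. It gives $\mathcal H\le C(L)$. By Lemma 4.1(b), the two explorers can make the same continuation with probability bounded below. The final frame has center $\ell$. ∎

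**Lemma 4.7.** *Let $X',Y'$ be as in Corollary 4.6, with $L$ large and $s=q^k$. Let $\Theta=F-\lambda G$, where $|\lambda|\le C$, and put*
$$e_j=\sup\{d(X)^{1/2}|\Theta(X)|:\ q^{j-1}\le d(X)\le q^j\}.$$
*Then*
$$|\Theta(X')-\Theta(Y')|\le Cs^{-1/2}\Big[L^{-\beta}\sum_{j=1}^kq^{-\beta(k-j)}e_j+s^{-\beta}\Big].$$

*Proof.* Let $R=Ls$ and $\epsilon_j=(q^j/R)^\beta$. Divide the evolution into stages $j=k,k-1,\dots,1$, where stage $j$ ends at $\tau=\tau_{q^j}$. Let $X,Y$ be states at the start of stage $j$ that agree in $B(z,R)$. Put $B=B(z,\sqrt{q^jR})$.

Apply Lemma 4.1 with $U$ the set of uncolored vertices in $B(z,R-2)$. With the Beurling estimate, it shows that the two laws, stopped at $\tau$ or on leaving $B$, differ in total variation by at most $C\epsilon_j$. By Lemma 2.6, each explorer has probability at most $C\epsilon_j$ of leaving $B$ and then completing the stage.

So if a function $\Xi$ is bounded by $\|\Xi\|$ at the end of the stage and vanishes when $\tau=\infty$, then
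$$|\mathbb E_X[\Xi(X_\tau)]-\mathbb E_Y[\Xi(Y_\tau)]|\le\mathbb E_X\big[|\Xi(X_\tau)-\Xi(Y_\tau)|;\ \gamma[0,\tau]\subset B\big]+C\epsilon_j\|\Xi\|.\tag{4.2}$$
On the right, $Y_\tau$ is obtained by the same continuation as $X_\tau$, so these two states again agree in $B(z,R)$.

For agreeing states at this scale, the Beurling estimate gives $|G(X)-G(Y)|\le Cq^{-j/2}\epsilon_j$. Apply (4.2) to $G$, and also use Lemma 2.3. We find that the defects $G(X)-\mathbb E_X[G(X_\tau)]$ and $G(Y)-\mathbb E_Y[G(Y_\tau)]$ differ by at most $Cq^{-j/2}\min\{\epsilon_j,q^{-uj}\}$. The function $F$ is an exact martingale. Thus (4.2) for $\Theta$ gives
$$|\Theta(X)-\Theta(Y)|\le\mathbb E_X\big[|\Theta(X_\tau)-\Theta(Y_\tau)|;\ \gamma[0,\tau]\subset B\big]+Cq^{-j/2}\big[\epsilon_je_j+\min\{\epsilon_j,q^{-uj}\}\big].$$

After stage 1, the same comparison up to $\tau_0$ bounds the remaining difference by $CR^{-\beta}$. Stage $j$ is started with probability at most $C(q^j/s)^{1/2}$. Iterating and summing over $j$ proves the lemma. ∎

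*Proof of Theorem 1.2.* Call $X$ *regular* if $S(X)\ge d(X)^{-u/2}$. For $k\ge2$, let $[\lambda_k^-,\lambda_k^+]$ be the smallest closed interval containing $F(X)/G(X)$ for all regular $X$ with $d(X)\ge q^k$. These intervals are nested, and they are bounded by (2.6). Let $o_k$ be their lengths, and set $o_0=o_1=o_2$. We show that $o_k$ decays exponentially.

Fix a large $k$. Put $s=q^k$, $r=M_Ls$, and
$$\Theta^+=\lambda_k^+G-F,\qquad\Theta^-=F-\lambda_k^-G.$$
Then $\Theta^++\Theta^-=o_kG$. For a state that is not regular, both $F$ and $G$ are $O(d^{-(1+u)/2})$. Hence
$$\Theta^\pm(X)\ge-Cd(X)^{-(1+u)/2}\qquad\text{whenever }d(X)\ge s.\tag{4.3}$$
For the same reason, the numbers $e_j$ for $\Theta^-$ satisfy $e_j\le Co_{j-1}+Cq^{-uj/2}$ for $j\le k$.

Let $X,Y\in\mathcal S_r$, and let $\pi$ be the partial coupling of Corollary 4.6. Stop each explorer at its stopping time from that corollary or at $\tau_{s+1}$, whichever comes first. On the support of $\pi$, the former comes first. By (2.7) and (4.3),
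$$\Theta^+(X)+\Theta^-(Y)\ge\int\big[o_kG(X')-\Theta^-(X')+\Theta^-(Y')\big]\,d\pi-Cs^{-(1+u)/2}.$$
By Lemma 4.2, $G(X')\ge c_4s^{-1/2}$ with $c_4$ absolute. Lemma 4.7 therefore gives
$$s^{1/2}\Big(\inf_{\mathcal S_r}\Theta^++\inf_{\mathcal S_r}\Theta^-\Big)\ge c_LB_k-Cs^{-\beta},\tag{4.4}$$
where
$$B_k=c_4o_k-CL^{-\beta}\sum_{j=0}^kq^{-\beta j}o_{k-j}.$$

Next let $X$ be regular with $d(X)\ge qr$, and run the explorer until $\tau_r$. By (2.7), $\mathbb E_X[G(X_{\tau_r})]=G(X)[1+O(r^{-u/2})]$. By (2.6), the states with $S<\epsilon_0$ contribute at most $C\epsilon_0G(X)$ to this mean. Choose $\epsilon_0$ so that $C\epsilon_0\le1/4$. Then
$$\mathbb P_X\{X_{\tau_r}\in\mathcal S_r\}\ge cr^{1/2}G(X).$$
Using (2.6), (2.7) and (4.3) once more, we get
$$\frac{\Theta^\pm(X)}{G(X)}\ge cr^{1/2}\max\Big\{0,\inf_{\mathcal S_r}\Theta^\pm\Big\}-Cr^{-u/2}.$$

Choose an integer $l$ with $q^l\ge qM_L$. For each sign, take the infimum over regular $X$ with $d(X)\ge q^{k+l}$, and add the two inequalities. With (4.4), this gives
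$$o_k-o_{k+l}\ge b_LB_k-C_Lq^{-\beta k}\tag{4.5}$$
for some $b_L>0$ and all large $k$. The left side is nonnegative, so we may decrease $b_L$ until $b_Lc_4<1$.

Now fix $L$ so large that the constants in $B_k$ satisfy $CL^{-\beta}\sum_{j\ge0}q^{-\beta j/2}\le c_4/2$. Suppose that $o_j\le Kq^{-vj}$ for all $j\le k$, where $v\le\beta/2$. Then (4.5) gives
$$o_{k+l}\le(1-b_Lc_4/2)Kq^{-vk}+C_Lq^{-\beta k}\le Kq^{-v(k+l)},$$
provided that $v$ is small and $K$ is large. By induction, $o_k\le Kq^{-vk}$ for all $k$.

The intervals therefore shrink to a point $c_*\ge0$. After decreasing $v$,
$$F(X)=c_*G(X)+O(d(X)^{-1/2-v})\tag{4.6}$$
for all states with $d(X)>0$. The constant does not depend on $z$, since orientation-preserving symmetries of $\mathbb T$ act transitively on the triangles. By Lemma 2.1, we can replace $S$ by $\sin\theta_D(z)$.

It remains to show that $c_*>0$. Take states with $S(X)\ge1/2$ and $d(X)\to\infty$. For a fixed large $s$, (2.7) gives $\mathbb E_X[G(X_{\tau_s})]\ge G(X)/2$. Hence $\mathbb P_X\{\tau_s<\infty\}\ge c\,d(X)^{-1/2}$. This event requires a visit to one of a bounded number of centers near $z$. If $c_*$ were zero, (4.6) would make its probability $o(d(X)^{-1/2})$. ∎
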